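\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Mx}{\mathcal{M}}
\newcommand{\norm}[1]{\left\|#1\right\|}

\title{Blow-up of Sobolev solutions of Euler equations\\ without compact support}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for a polytropic gas with $1<\gamma\leq2$ in dimension $d\geq2$, every non-trivial solution of the compressible Euler equations whose symmetrised data are in $H^m$ and have a finite moment of inertia blows up in finite time. This removes the hypothesis of compact support from a theorem of Makino, Ukai and Kawashima. There is no condition of size or symmetry, and vorticity and variable entropy are allowed. The proof bounds the volume of a material ball by means of a Lipschitz truncation of the initial velocity, and compares this bound with the dispersion of the gas. For $\gamma\leq1+2/d$, it gives the optimal exponent of integrability for the gradient of the initial velocity. Under a little more decay, blow-up holds for every $\gamma>1$ and every gas of finite mass.

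\medskip
\noindent\textit{2020 Mathematics Subject Classification:} 35Q31, 35B44, 35L60, 76N10.
\end{abstract}

\section{Introduction}

This paper deals with the life span of a smooth flow of gas whose density tends to zero at infinity. The density $\rho$, the velocity $u$ and the entropy $s$ obey the Euler equations in $\R^d$,
\begin{equation}\label{eq:euler}
\left\{
\begin{array}{l}
\partial_t\rho+\dv(\rho u)=0\,,\\
\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla p=0\,,\\
\partial_ts+u\cdot\nabla s=0\,,
\end{array}\right.
\qquad p=\rho^\gamma e^s\,,\quad \gamma>1\,.
\end{equation}
T.~Makino, S.~Ukai \& S.~Kawashima \cite{MUK} showed that this system is locally well posed in $H^m$, vacuum included, for the unknown
\[
V=(\pi,u,s)\,,\qquad \pi=\frac{2\sqrt\gamma}{\gamma-1}\,p^{\frac{\gamma-1}{2\gamma}}\,.
\]
They also proved that the life span is finite when $\rho_0\not\equiv0$ and both $\rho_0$ and $u_0$ have compact support. In the opposite direction, D.~Serre \cite{Se97} and M.~Grassin \cite{Gr} obtained global solutions when the density is small and the velocity is expansive. Their velocities are not in $H^m$. One is thus led to ask whether the class $H^m$ of the local theory contains any non-trivial global solution, or in other words whether the blow-up in \cite{MUK} is only an effect of the compact support.

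In dimension one, G.~Chen, G.-Q.~Chen \& S.~Zhu \cite{CCZ} have characterised the global isentropic solutions with vacuum at infinity. In higher dimension, the answers known to us are partial. J.-Y.~Chemin \cite{Ch} gave blow-up criteria and dispersive estimates for gases of finite mass. When $\rho_0$ is supported in a smooth bounded domain, D.~Serre \cite{Se15} obtains blow-up by comparing these estimates with the volume enclosed by the vacuum boundary. T.~Suzuki \cite{Su} excludes global irrotational flows, and Z.~Lei, Y.~Du \& Q.~Zhang \cite{LDZ} treat a class of radial data. For general flows of positive density, the criteria of Y.~Cho \& B.~J.~Jin \cite{CJ} and O.~Rozanova \cite[Section 3.1]{Ro} that apply without viscosity bear on the large time behaviour of the unknown solution. The results of T.~C.~Sideris \cite{Si} and the recent theorem of S.~Klainerman, Q.~Wang, S.~Yang \& P.~Yu \cite{KWYY} concern another regime, that of perturbations of a constant positive density.

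We answer the question for gases with a finite moment of inertia and $\gamma\leq2$. This range contains all the exponents $\gamma\leq1+2/d$ of kinetic theory, as well as the shallow water equations. By a classical solution we mean that $V$ is of class $C^1$; nothing is required of it at infinity (Definition \ref{def:sol}).

\begin{theorem}\label{thm:main}
Let $d\geq2$, $1<\gamma\leq2$ and $m>1+d/2$. Let $(\pi_0,u_0,s_0)\in H^m(\R^d)$ with $\pi_0\geq0$, $(\pi_0,u_0)\not\equiv0$ and
\begin{equation}\label{eq:inertia}
I=\int_{\R^d}|x|^2\rho_0\dd x<\infty\,.
\end{equation}
Then (\ref{eq:euler}) has no global classical solution with these data. If $\gamma\leq\frac32-\frac1d$, the same is true without (\ref{eq:inertia}).
\end{theorem}

In fact, only the gradient of the velocity has to decay. We measure this decay with the function
\begin{equation}\label{eq:eta}
\eta(y)=\norm{\pi_0}_{H^m(B(y,1))}+\norm{\D u_0}_{H^{m-1}(B(y,1))}\,,
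\end{equation}
and we introduce two exponents $q_0<q_*$:
\[
q_0=\frac{d}{1+d(\gamma-1)}\,,\qquad q_*=\min\Big(d,\frac2{\gamma-1}\Big)\,.
\]

\begin{theorem}\label{thm:Lq}
Let $d\geq2$, $\gamma>1$, $m>1+d/2$ and $1<q<\infty$. Assume that $\rho_0\not\equiv0$ and that
\begin{description}
\item[(H1)] $\pi_0\geq0$ and $\sup_y\norm{V_0}_{H^m(B(y,1))}<\infty$,
\item[(H2)] $\eta\in L^q(\R^d)$,
\item[(H3)] either $q\leq q_*$ and (\ref{eq:inertia}) holds, or $q\leq q_0$.
\end{description}
Then (\ref{eq:euler}) has no global classical solution with data $V_0$.
\end{theorem}

For $\gamma\leq1+2/d$ we have $q_*=d$, and this value is optimal: there are global solutions satisfying \textbf{(H1)}, (\ref{eq:inertia}) and $\eta\in L^q$ for all $q>d$ (Proposition \ref{prop:example}). Our last result holds for every $\gamma$ and needs no moment.

\begin{theorem}\label{thm:all}
Let $d\geq2$, $\gamma>1$, $m>1+d/2$ and $\pi_0\geq0$. Assume that $0<\int\rho_0<\infty$ and that one of the following conditions is satisfied:
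\begin{description}
\item[(A)] $V_0\in H^m(\R^d)$ and $(1+|x|^2)^{1/4}(\pi_0,u_0)\in H^m(\R^d)$,
\item[(B)] $V_0\in H^m(\R^d)$ and the data are rotationally symmetric,
\item[(C)] $m$ is an integer, $V_0\in C^m$, and for $|\alpha|\leq m$ we have, as $|x|\to\infty$,
\[
\partial^\alpha(\pi_0,u_0)=o(|x|^{-|\alpha|})\,,\qquad \partial^\alpha s_0=O(|x|^{-|\alpha|})\,.
\]
\end{description}
Then (\ref{eq:euler}) has no global classical solution with data $V_0$.
\end{theorem}

In \textbf{(C)} the velocity may tend to zero arbitrarily slowly, and $o$ cannot be replaced by $O$. Two cases are left open for data which are merely in $H^m$: that of $\gamma>2$, and that of an infinite moment of inertia with $\gamma>\frac32-\frac1d$.

As in \cite{Se15}, the contradiction in Theorems \ref{thm:main} and \ref{thm:Lq} comes from a comparison of volumes. The difficulty is that no vacuum boundary encloses the gas. The data may decay very slowly along some directions, so that the local theory need not control the solution for long enough on any surface surrounding the origin. We do without such a surface. Near a point $y$ where $\eta$ is small compared to $1/T$, a classical solution follows the free motion $y+tu_0(y)$ up to time $T$, whatever happens elsewhere. By a Lipschitz truncation of $u_0$, we show that these free trajectories fill the whole space at time $T$, except for a set of volume $o(T^q)$. A fixed portion of the gas has to fit into this remainder, whereas dispersion requires a volume of order $T^{q_*}$.

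Section \ref{sec:first} collects the basic properties of the system. Theorems \ref{thm:main} and \ref{thm:Lq} are proved in Section \ref{sec:proof}, and Theorem \ref{thm:all} in Section \ref{sec:all}. The proofs of three lemmas are postponed to Section \ref{sec:tec}.

\section{Equations and first properties}\label{sec:first}

We write $B_R=B(0,R)$, and $\D$ is the differential in space. The index $m>1+d/2$ need not be an integer; on a ball, $H^m$ carries the Sobolev--Slobodeckij norm.

\subsection{Symmetrisation}

Let $\kappa=(\gamma-1)/2$. The density and the pressure are recovered from $\pi\geq0$ and $s$ by
\begin{equation}\label{eq:rhop}
\rho=e^{-s/\gamma}\Big(\frac{\kappa\pi}{\sqrt\gamma}\Big)^{1/\kappa}\,,\qquad
p=\Big(\frac{\kappa\pi}{\sqrt\gamma}\Big)^{\gamma/\kappa}=\frac{\kappa^2}{\gamma}\,e^{s/\gamma}\pi^2\rho\,.
\end{equation}
Following \cite{MUK}, we write (\ref{eq:euler}) as
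\begin{equation}\label{eq:sym}
\left\{
\begin{array}{l}
\partial_t\pi+u\cdot\nabla\pi+\kappa\pi\dv u=0\,,\\
\partial_tu+(u\cdot\nabla)u+\kappa e^{s/\gamma}\pi\nabla\pi=0\,,\\
\partial_ts+u\cdot\nabla s=0\,.
\end{array}\right.
\end{equation}

\begin{definition}\label{def:sol}
A \emph{classical solution} on $[0,T]$ is a solution $V\in C^1([0,T]\times\R^d)$ of (\ref{eq:sym}), not necessarily bounded. It is \emph{global} if it is defined for all $t\geq0$.
\end{definition}

Where $\rho>0$, this is the usual notion of $C^1$ solution of (\ref{eq:euler}). The system (\ref{eq:sym}) has the form $\partial_tV+\sum_jA_j(V)\partial_jV=0$, and the matrices $SA_j$ are symmetric for $S(V)=\mathrm{Diag}(1,e^{-s/\gamma}I_d,1)$. For $|\xi|=1$, the eigenvalues of $\sum_j\xi_jA_j(V)$ are bounded in modulus by
\[
\sigma(V)=|u|+\kappa|\pi|e^{s/(2\gamma)}\,.
\]
Finally, if $V$ is a solution, $y,w\in\R^d$ and $r,\lambda>0$, a direct computation shows that
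\begin{equation}\label{eq:scaling}
\tilde V(t,x)=\Big(\frac\pi\lambda,\frac{u-w}\lambda,s\Big)\Big(\frac{rt}\lambda,\;y+\frac{rt}\lambda w+rx\Big)
\end{equation}
is also a solution.

\subsection{Conservation laws}

A \emph{particle} is an integral curve of $u$. We denote by $X(t,a)$ the particle issued from $a$, and by $J=\det\D_aX$ the Jacobian. As long as the particle exists, $\partial_tJ=J\dv u$, so that
\begin{equation}\label{eq:lag}
s(t,X)=s_0\,,\quad \pi(t,X)=\pi_0J^{-\kappa}\,,\quad \rho(t,X)=\rho_0J^{-1}\,,\quad p(t,X)=p_0J^{-\gamma}\,.
\end{equation}
In particular $\pi$ remains non-negative along it. Let $\dot f=\partial_tf+u\cdot\nabla f$. By (\ref{eq:rhop}), $p$ is $C^1$ and $\rho\dot u=-\nabla p$. If $f$ is $C^1$ and carried by the particles issued from a compact set, the change of variables $x=X(t,a)$ gives
\begin{equation}\label{eq:transport}
\frac{\mathrm d}{\mathrm dt}\int\rho f=\int\rho\dot f\,,\qquad
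\frac{\mathrm d}{\mathrm dt}\int pf=\int p\big(\dot f-(\gamma-1)f\dv u\big)\,.
\end{equation}
These formulas do not require $\rho$ to be differentiable. We denote the initial mass and energy by
\[
M=\int_{\R^d}\rho_0\,,\qquad E=\int_{\R^d}\Big(\frac12\rho_0|u_0|^2+\frac{p_0}{\gamma-1}\Big)\,.
\]

\subsection{Local existence and uniqueness}

The following statement is the standard existence theorem for symmetrisable systems \cite[Chap.~10]{BS}, \cite{Ka}, combined with the Sobolev embedding.

\begin{theorem}\label{thm:loc}
For all $K>0$ there exist $\tau>0$ and $\Lambda\geq1$ such that, if $\norm{W_0}_{H^m(\R^d)}\leq K$, then (\ref{eq:sym}) has a solution $W\in C^0([0,\tau];H^m)\cap C^1([0,\tau];H^{m-1})$ with data $W_0$. It is classical and $|W|+|\D W|\leq\Lambda$ on $[0,\tau]\times\R^d$.
\end{theorem}

We apply it to truncated data, and return to the original data by uniqueness in cones. This technique is used for the Euler equations with vacuum in \cite{Gr} and \cite{Me}. We recall the argument, because it matters here that the slope of the cone depends on only one of the two solutions.

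\begin{proposition}\label{prop:uniq}
Let $W,\tilde W$ be $C^1$ solutions of (\ref{eq:sym}) on the cone $\mathcal C=\{0\leq t\leq\tau,\ |x|\leq r-\sigma_0t\}$, with $\sigma_0\tau<r$. If $\sigma(W)\leq\sigma_0$ on $\mathcal C$ and $W=\tilde W$ at $t=0$, then $W=\tilde W$ on $\mathcal C$.
\end{proposition}

\begin{proof}
The difference $Z=\tilde W-W$ satisfies
\[
\partial_tZ+\sum_jA_j(W)\partial_jZ=\sum_j\big(A_j(W)-A_j(\tilde W)\big)\partial_j\tilde W\,.
\]
Both solutions and their first derivatives are bounded on the compact set $\mathcal C$. Hence, with $S$ and $A_j$ evaluated at $W$,
\[
\partial_t(Z\cdot SZ)+\sum_j\partial_j(Z\cdot SA_jZ)\leq C\,Z\cdot SZ\,.
\]
We integrate on $B_{r-\sigma_0t}$. Since $|\sum_j\xi_jZ\cdot SA_jZ|\leq\sigma_0Z\cdot SZ$ for $|\xi|=1$, the boundary terms have a good sign. Thus $e(t)=\int_{B_{r-\sigma_0t}}Z\cdot SZ$ satisfies $e'\leq Ce$ and $e(0)=0$, and so vanishes.
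\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:Lq}}\label{sec:proof}

We first describe the solution near a point where the data are close to a uniformly moving vacuum. We then estimate the volume of $X(t,B_R)$ from above and from below.

\subsection{Local estimates}

\begin{proposition}\label{prop:cyl}
Let $K>0$. There exist $\delta>0$ and $\Lambda\geq1$, depending only on $K,d,m,\gamma$, with the following property. Let $V$ be a classical solution on $[0,T]$, and let $y,w\in\R^d$ and $r>0$ be such that
\begin{equation}\label{eq:small}
\norm{(\pi_0,u_0-w)(y+r\,\cdot)}_{H^m(B_1)}\leq\frac{\delta r}T\,,\qquad \norm{s_0(y+r\,\cdot)}_{H^m(B_1)}\leq K\,.
\end{equation}
Let $Q=\{(t,x)\,;\ 0\leq t\leq T,\ |x-y-tw|\leq r/4\}$. Then:
\begin{enumerate}
\item On $Q$, we have
\begin{equation}\label{eq:cyl}
|(\pi,u-w)|+r|\D(\pi,u)|\leq\frac r{16T}\,,\qquad |s|+r|\D s|\leq\Lambda\,.
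\end{equation}
\item A particle $x(t)$ such that $|x(t_0)-y-t_0w|\leq r/8$ for some $t_0\in[0,T]$ exists and stays in $Q$ on the whole of $[0,T]$. Moreover, two values of $x(t)-tw$ differ by at most $r/16$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\phi\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$, and let $C_\phi$ be the norm of the multiplication by $\phi$ from $H^m(B_1)$ to $H^m(\R^d)$. Let $\tau,\Lambda$ be given by Theorem \ref{thm:loc} for the bound $C_\phi(1+K)$. We set
\[
\sigma_0=\Lambda+\kappa\Lambda e^{\Lambda/(2\gamma)}\,,\qquad \delta=\min\Big(\tau,\frac1{4\sigma_0},\frac1{16\Lambda}\Big)\,.
\]
Define $\tilde V$ by (\ref{eq:scaling}) with $\lambda=\delta r/T$. It is a classical solution on $[0,\delta]$, and $\|\tilde V(0)\|_{H^m(B_1)}\leq1+K$. Let $W$ be the solution with data $\phi\tilde V(0)$ given by Theorem \ref{thm:loc}. As $\sigma(W)\leq\sigma_0$, Proposition \ref{prop:uniq} gives $\tilde V=W$ for $t\leq\delta$ and $|x|\leq\frac12-\sigma_0t$. In particular, $|\tilde V|+|\D\tilde V|\leq\Lambda$ for $t\leq\delta$ and $|x|\leq\frac14$. Since $\Lambda\lambda\leq r/(16T)$, this yields (\ref{eq:cyl}).

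While a particle is in $Q$, the derivative of $x(t)-tw$ is bounded by $r/(16T)$. Since $\frac18+\frac1{16}<\frac14$, the particle of the second statement cannot reach the lateral boundary of $Q$, either forward or backward in time.
\end{proof}

\subsection{Volume estimates}

Let $\Mx f(y)=\sup_{r>0}|B_r|^{-1}\int_{B(y,r)}|f|$ be the maximal function of $f$. The next two lemmas are proved in Section \ref{sec:tec}.

\begin{lemma}\label{lem:eta}
Under \textbf{(H1)}, the function $\eta$ is continuous, and:
\begin{enumerate}
\item There exists $C_0=C_0(d,m)$ such that, for all $y$,
\[
|\pi_0(y)|+|\D u_0(y)|+\norm{(\pi_0,u_0-u_0(y))}_{H^m(B(y,1))}\leq C_0\,\eta(y)\,.
\]
\item If $(\pi_0,u_0)\in H^m(\R^d)$, then $\norm\eta_{L^2}\leq C\norm{(\pi_0,u_0)}_{H^m}$.
\item If $\eta\in L^q$ with $1<q<\infty$, then $\Mx\eta$ tends to $0$ at infinity and
\[
|\{\Mx\eta>\lambda\}|=o(\lambda^{-q})\quad\text{as }\lambda\to0\,.
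\]
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:max}
For $f\in C^1(\R^d;\R^d)$ and $y,z\in\R^d$,
\[
|f(y)-f(z)|\leq2^d|y-z|\big(\Mx(\D f)(y)+\Mx(\D f)(z)\big)\,.
\]
\end{lemma}

\paragraph{Upper bound.}
This is the main step. The truncation along the level sets of a maximal function is borrowed from the calculus of variations, see E.~Acerbi \& N.~Fusco \cite{AF}.

\begin{proposition}\label{prop:upper}
Assume \textbf{(H1)} and \textbf{(H2)}, and let $K>0$ be an upper bound for $\sup_y\norm{s_0}_{H^m(B(y,1))}$. There exists $\varepsilon=\varepsilon(K,d,m,\gamma)>0$ such that every classical solution on $[0,T]$ satisfies:
\begin{enumerate}
\item $V$ and $\D V$ are bounded on $[0,T]\times\R^d$. In particular, $X(t,\cdot)$ is a diffeomorphism of $\R^d$ for all $t\in[0,T]$.
\item For all $R>0$,
\begin{equation}\label{eq:upper}
|X(T,B_R)|\leq\Big(\frac32\Big)^d\Big(|B_{R+1}|+\big|\{\Mx\eta>\varepsilon/T\}\big|\Big)\,.
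\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\delta$ be given by Proposition \ref{prop:cyl}. We set
\[
\varepsilon=C_0^{-1}\min(\delta,2^{-d-2})\,,\qquad G=\{y\in\R^d\,;\ \Mx\eta(y)\leq\varepsilon/T\}\,.
\]
The complement $G^c$ is bounded, by Lemma \ref{lem:eta}. As $\eta$ is continuous, $\eta\leq\Mx\eta$ everywhere. Consequently, every $y\in G$ satisfies (\ref{eq:small}) with $r=1$ and $w=u_0(y)$.

Since $|\D u_0|\leq C_0\eta$, Lemma \ref{lem:max} shows that the restriction of $u_0$ to $G$ is Lipschitz with constant $1/(2T)$. By Kirszbraun's theorem, it has an extension $v:\R^d\to\R^d$ with the same constant. For $t\in[0,T]$, the map
\[
\Psi_t(y)=y+t\,v(y)
\]
is Lipschitz with constant $3/2$, and it is a bijection of $\R^d$ by the contraction principle.

Thus every point of $[0,T]\times\R^d$ can be written $(t,\Psi_t(y))$. If $y\in G$, this point is $(t,y+tu_0(y))$. It lies on the axis of a cylinder where (\ref{eq:cyl}) holds, with $|w|\leq\norm{u_0}_{L^\infty}$. The points for which $y\in G^c$ form a bounded set, on which $V$ and $\D V$ are bounded by continuity. This proves the first statement.

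Let now $a\in B_R$, and write $X(T,a)=\Psi_T(y)$. If $y\in G$, the particle issued from $a$ is on the axis of the cylinder at time $T$. The second part of Proposition \ref{prop:cyl} then gives $|a-y|\leq1/16$, hence $y\in B_{R+1}$. We have shown that
\[
X(T,B_R)\subset\Psi_T\big(B_{R+1}\cup G^c\big)\,,
\]
and (\ref{eq:upper}) follows from the Lipschitz bound on $\Psi_T$.
\end{proof}

\paragraph{Lower bound.}
In Section \ref{sec:disp} we derive the following lemma from the dispersive estimates of \cite{Ch,Se97} and \cite{Se18}.

\begin{lemma}\label{lem:lower}
Let $V$ be a classical solution on $[0,T]$, with $V$ and $\D V$ bounded, $\pi_0\geq0$ and $M<\infty$. Let $R$ be such that $\mu=\int_{B_R}\rho_0>0$, and let $\bar s=\norm{s_0}_{L^\infty}$. Then $E<\infty$ and
\begin{equation}\label{eq:lower0}
\int_0^T|X(t,B_R)|^{-1/q_0}\dd t\leq C_d\,e^{\bar s}\mu^{-\gamma-1/d}M^{1/d}\sqrt{ME}\,.
\end{equation}
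If in addition $I<\infty$ and $T\geq1$, then
\begin{equation}\label{eq:lower}
|X(T,B_R)|\geq\left(\frac{e^{-\bar s}\mu^\gamma}{(\gamma-1)(E+I)}\right)^{\frac1{\gamma-1}}T^{q_*}\,.
\end{equation}
\end{lemma}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:Lq}]
In both cases of \textbf{(H3)} we have $q\leq1/\kappa$. As $\eta$ and $s_0$ are bounded, (\ref{eq:rhop}) and Lemma \ref{lem:eta} give $\rho_0\leq C\eta^{1/\kappa}\leq C'\eta^q$. Hence $M<\infty$.

Assume that a global classical solution exists, and fix $R$ such that $\int_{B_R}\rho_0>0$. By Proposition \ref{prop:upper}, Lemma \ref{lem:lower} applies for every $T$. By (\ref{eq:upper}) and Lemma \ref{lem:eta},
\[
|X(T,B_R)|=o(T^q)\quad\text{as }T\to\infty\,.
\]
If $I<\infty$ and $q\leq q_*$, this contradicts (\ref{eq:lower}). If $q\leq q_0$, the integrand in (\ref{eq:lower0}) exceeds $1/t$ for large $t$. This is impossible, since the right-hand side does not depend on $T$.
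\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:eta}, \textbf{(H1)} and \textbf{(H2)} hold with $q=2$. We have $q_*\geq2$ because $d\geq2$ and $\gamma\leq2$, and $q_0\geq2$ when $\gamma\leq\frac32-\frac1d$. If $\pi_0\not\equiv0$, Theorem \ref{thm:Lq} applies.

There remains the case where $\pi_0\equiv0$ and $w=u_0(a)\neq0$ for some $a$. For a global solution, Proposition \ref{prop:upper} and (\ref{eq:lag}) show that $\pi\equiv0$, and that $X(t,y)=y+tu_0(y)$ is one-to-one for all $t$. But $u_0$ tends to $0$ at infinity. So, for $t$ large, $y\mapsto a+tw-tu_0(y)$ maps the closed ball of centre $a+tw$ and radius $t|w|/2$ into itself. Brouwer's theorem provides a point $y$ of this ball such that $X(t,y)=X(t,a)$. As $a$ is not in the ball, this is a contradiction.
\end{proof}

\begin{remark}
For $d\geq3$, $\gamma<2$ and $\rho_0\not\equiv0$, the proof gives an explicit bound on the life span. Take $R^2=2I/M$, so that $\mu\geq M/2$, and use $|\{\Mx\eta>\lambda\}|\leq C\lambda^{-2}\norm\eta_{L^2}^2$ in (\ref{eq:upper}). If a classical solution exists up to $T\geq1$, then
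\[
T^{q_*-2}\leq C\Big(\frac{E+I}{M^\gamma}\Big)^{\frac1{\gamma-1}}\Big(\big(1+I/M\big)^{d/2}+\norm{(\pi_0,u_0)}_{H^m}^2\Big)\,,
\]
where $q_*>2$ and $C$ depends only on $d,m,\gamma$ and $\norm{s_0}_{H^m}$.
\end{remark}

\subsection{Optimality}

The solutions of \cite{Se97,Gr} can be modified in the vacuum region so as to have a bounded velocity.

\begin{proposition}\label{prop:example}
For all $d\geq2$ and $\gamma>1$, there is a global classical solution with $s_0=0$, $\pi_0\in C_c^\infty(\R^d)$ non-negative and non-zero, and
\[
|\partial^\alpha u_0(x)|\leq C_\alpha(1+|x|)^{-|\alpha|}\quad\text{for all }\alpha\,.
\]
In particular $\eta(y)\leq C(1+|y|)^{-1}$, so that $\eta\in L^q$ for all $q>d$.
\end{proposition}

\begin{proof}
Let $\pi_0\in C_c^\infty(B_1)$ be non-negative and non-zero. We apply Grassin's theorem \cite{Gr} to the initial velocity $x\mapsto x$. It states that, if $\norm{\pi_0}_{H^m}$ is small enough, there is a global isentropic solution $V^1$ such that
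\[
\Big(\pi^1,u^1-\frac x{1+t}\Big)\in C^0(\R_+;H^m)\cap C^1(\R_+;H^{m-1})\,.
\]
A particle issued from $|a|\geq1$ carries $\pi^1=0$, and so keeps the velocity $a$. Hence $V^1=(0,\frac x{1+t},0)$ for $|x|\geq1+t$.

Let $f$ be smooth and non-decreasing, with $f(r)=r$ on $[0,2]$ and $f$ constant on $[3,\infty[$. Let $u_0(x)=f(|x|)x/|x|$. For all $t\geq0$, the map $a\mapsto a+tu_0(a)$ is a diffeomorphism. The formula $\bar u(t,a+tu_0(a))=u_0(a)$ therefore defines a global solution $(0,\bar u,0)$ of (\ref{eq:sym}). It coincides with $V^1$ for $1+t\leq|x|\leq2(1+t)$. We take $V=V^1$ for $|x|\leq2(1+t)$ and $V=(0,\bar u,0)$ elsewhere.
\end{proof}

This proves the two claims of optimality made in the introduction.

\section{Proof of Theorem \ref{thm:all}}\label{sec:all}

Under \textbf{(A)}, \textbf{(B)} or \textbf{(C)}, Proposition \ref{prop:cyl} applies on whole spheres, for times much longer than their radii. We can then localise the classical virial argument of \cite{Si,MUK}.

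\subsection{A criterion on a sequence of spheres}

\begin{proposition}\label{prop:spheres}
Let $V_0\in H^m_{\mathrm{loc}}(\R^d)$, with $\pi_0\geq0$ and $0<M<\infty$. Assume that there exist $R_n\to\infty$, $r_n\in\,]0,R_n]$ and $K>0$ such that
\begin{gather*}
\frac{R_n}{r_n}\sup_{|y|=R_n}\norm{(\pi_0,u_0)(y+r_n\,\cdot)}_{H^m(B_1)}\longrightarrow0\,,\\
\sup_{|y|=R_n}\norm{s_0(y+r_n\,\cdot)}_{H^m(B_1)}\leq K\,.
\end{gather*}
Then there is no global classical solution with data $V_0$.
\end{proposition}

\begin{proof}
Assume that there is one. We can choose $T_n$ such that $T_n/R_n\to\infty$ and (\ref{eq:small}) holds with $w=0$, $r=r_n$, $T=T_n$ at every point of the sphere $|y|=R_n$. We drop the index $n$; the constants below do not depend on it.

\emph{Confinement.} Let $\mathcal A=\{R-r/8\leq|a|\leq R+r/8\}$. By Proposition \ref{prop:cyl}, the particles issued from $\mathcal A$ move by at most $r/16$ during $[0,T]$, and (\ref{eq:cyl}) holds along them. A particle issued from $|a|<R-r/8$ cannot reach the sphere $|x|=R$ during $[0,T]$, since it would then have started within $r/16$ of this sphere. So $X(t,\cdot)$ is defined on $B_{R+r/8}$ for $t\leq T$, with values in $B_{2R}$.

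Let $\chi_0\in C_c^\infty(B_{R+r/8};[0,1])$ be equal to $1$ on $B_R$, with $|\nabla\chi_0|\leq C/r$. Define $\chi(t,X(t,a))=\chi_0(a)$, and $\chi=0$ elsewhere. Then $\chi$ is $C^1$, $\dot\chi=0$, and $\nabla\chi(t,\cdot)$ is supported in $X(t,\mathcal A)$. Along the particles issued from $\mathcal A$ we have $|\D u|\leq1/(16T)$. Hence $|(\D_aX)^{-1}|\leq e^{1/16}$ there, and $|\nabla\chi|\leq C/r$. By (\ref{eq:rhop}) and (\ref{eq:cyl}), we also have $|u|\leq r/T$ and $p\leq C\rho\,r^2/T^2$ on $X(t,\mathcal A)$. Therefore
\begin{equation}\label{eq:flux}
\int p\,|\nabla\chi|\dd x\leq\frac{CMr}{T^2}\,.
\end{equation}

\emph{Energy and virial.} We introduce
\[
\mathcal E(t)=\int\chi\Big(\frac12\rho|u|^2+\frac p{\gamma-1}\Big)\dd x\,,\qquad F(t)=\int\chi\rho\,x\cdot u\dd x\,.
\]
From (\ref{eq:transport}), $\rho\dot u=-\nabla p$ and an integration by parts, we get
\[
\mathcal E'=\int p\,u\cdot\nabla\chi\,,\qquad F'=\int\chi\big(\rho|u|^2+d\,p\big)+\int p\,x\cdot\nabla\chi\,.
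\]
Let $c_1=\min(2,d(\gamma-1))$. Using (\ref{eq:flux}) and $r\leq R$, we obtain on $[0,T]$
\[
|\mathcal E(t)-\mathcal E(0)|\leq CM\frac{R^2}{T^2}\,,\qquad F'(t)\geq c_1\mathcal E(t)-CM\frac{R^2}{T^2}\,.
\]
Since $\rho_0\not\equiv0$, there is $e_0>0$ such that $\mathcal E(0)\geq e_0$ for $n$ large. As $R/T\to0$, we have for $n$ large $\mathcal E(t)\leq2\mathcal E(0)$ and $F'(t)\geq c_1\mathcal E(0)/2$. On the other hand, the Cauchy--Schwarz inequality gives
\[
|F(t)|\leq2R\sqrt{2M\mathcal E(t)}\leq4R\sqrt{M\mathcal E(0)}\,.
\]
Integrating $F'$ on $[0,T]$, we find $T/R\leq16c_1^{-1}\sqrt{M/e_0}$. This contradicts $T/R\to\infty$.
\end{proof}

\subsection{Conclusion}

In case \textbf{(C)}, we take $R_n=n$ and $r_n=n/2$. If $|y|=n$, then $|x|\geq r_n$ on $B(y,r_n)$. The rescaled derivatives $r_n^{|\alpha|}\partial^\alpha(\pi_0,u_0)$ thus tend to $0$ uniformly on these balls, and those of $s_0$ are bounded. Proposition \ref{prop:spheres} applies.

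In cases \textbf{(A)} and \textbf{(B)}, we take $r_n=1$. Let $a_n$ be the maximum of $\norm{(\pi_0,u_0)}_{H^m(B(y,1))}$ over $|y|=n$, attained at $y_n$. For a family of balls $B$ with bounded overlap, we have
\[
\sum_B\norm f_{H^m(B)}^2\leq C\norm f_{H^m(\R^d)}^2\,.
\]
In case \textbf{(A)}, we apply this to $f=(1+|x|^2)^{1/4}(\pi_0,u_0)$ and to the balls $B(y_n,1)$, on which the norm of $f$ is at least $c\,n^{1/2}a_n$. In case \textbf{(B)}, we apply it to $f=(\pi_0,u_0)$ and, for each $n$, to at least $c\,n^{d-1}$ disjoint rotated copies of $B(y_n,1)$. In both cases we obtain $\sum_nn\,a_n^2<\infty$. As $\sum1/n$ diverges, $n\,a_n\to0$ along a subsequence, and Proposition \ref{prop:spheres} applies again. \qed

\section{Technical tools}\label{sec:tec}

\subsection{Lemmas \ref{lem:eta} and \ref{lem:max}}

\begin{proof}[Proof of Lemma \ref{lem:eta}]
The squares of the norms in (\ref{eq:eta}) are integrals of locally integrable functions over $B(y,1)$ or $B(y,1)\times B(y,1)$. So $\eta$ is continuous.

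1. As $m-1>d/2$, the Sobolev embedding bounds $|\pi_0|$ and $|\D u_0|$ on $B(y,1)$ by $C\eta(y)$. By the mean value theorem, the same bound holds for $|u_0-u_0(y)|$. The other terms of the $H^m$ norm are part of $\eta(y)$.

2. We integrate $\eta^2$ in $y$ and use Fubini's theorem. A given point, or pair of points, belongs to $B(y,1)$ only for $y$ in a set of measure at most $|B_1|$.

3. Cover the closed unit ball by finitely many balls $B(z_i,1/4)$ with $|z_i|\leq1$. Two points of $B(y,1)$ at distance less than $1/4$ lie in a common ball $B(y+z_i,1/2)$. The contribution of the other pairs to the fractional semi-norm is controlled by the integer part of the norm. Hence, for $k=m$ or $k=m-1$,
\[
\norm f_{H^k(B(y,1))}\leq C\sum_i\norm f_{H^k(B(y+z_i,1/2))}\,.
\]
The ball $B(y+z_i,1/2)$ is contained in $B(z,1)$ for each of its points $z$. Averaging over these points, we get
\[
\eta(y)\leq C\int_{B(y,2)}\eta\leq C'\norm\eta_{L^q(B(y,2))}\,,
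\]
so $\eta$ tends to $0$ at infinity. Treating separately the radii smaller and larger than $L$, we have
\[
\Mx\eta(y)\leq\sup_{B(y,L)}\eta+|B_L|^{-1/q}\norm\eta_{L^q}\,.
\]
Letting $|y|\to\infty$ and then $L\to\infty$, we see that $\Mx\eta$ tends to $0$ at infinity.

Finally, $\Mx\eta\in L^q$ by the Hardy--Littlewood theorem, since $q>1$. The functions $\lambda^q\mathbf 1_{\{\Mx\eta>\lambda\}}$ are dominated by $(\Mx\eta)^q$ and tend to $0$ pointwise as $\lambda\to0$. Their integrals therefore tend to $0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:max}]
This inequality is classical. Let $r=|y-z|$. Integrating along the segments issued from $y$, we have
\[
\frac1{|B_r|}\int_{B(y,r)}|f-f(y)|\leq r\int_0^1\frac1{|B_{\theta r}|}\int_{B(y,\theta r)}|\D f|\dd x\dd\theta\leq r\,\Mx(\D f)(y)\,,
\]
and similarly at $z$. We then average $|f(y)-f(z)|\leq|f(x)-f(y)|+|f(x)-f(z)|$ over the ball of centre $(y+z)/2$ and radius $r/2$, which lies in $B(y,r)\cap B(z,r)$.
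\end{proof}

\subsection{Dispersive estimates}\label{sec:disp}

\begin{proof}[Proof of Lemma \ref{lem:lower}]
Since $V$ and $\D V$ are bounded, so are $\dot u$ and $X(t,a)-a$, and $\rho|u|^2+p+|\nabla p|\leq C\rho$. In particular $E<\infty$. By dominated convergence in the variable $a$, the formulas (\ref{eq:transport}) extend to functions $f$ such that $f$ and $\dot f$ are bounded. If $I<\infty$, they extend to functions such that $f$ and $\dot f$ are $O(1+|x|^2)$. The same bounds justify the integrations by parts below. As $\int\rho u\cdot\dot u=\int p\dv u$, the mass and the energy are conserved.

Let $\Omega_t=X(t,B_R)$. By (\ref{eq:lag}), $\int_{\Omega_t}\rho=\mu$ and $\rho^\gamma\leq e^{\bar s}p$. H\"older's inequality gives, for $\beta>1$,
\begin{equation}\label{eq:holder}
\mu^\beta\,|\Omega_t|^{1-\beta}\leq\int_{\R^d}\rho^\beta\dd x\,.
\end{equation}

\emph{Proof of (\ref{eq:lower0}).} We use the compensated integrability estimate of D.~Serre \cite[Section 3]{Se18}. Let $\rho,p\geq0$ and $u$ be locally bounded and satisfy the first two equations of (\ref{eq:euler}) in the sense of distributions, with $\rho+\rho|u|^2+p\in L^1(]0,T[\times\R^d)$. The estimate states that
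\[
\int_0^T\!\!\int_{\R^d}\rho^{1/d}p\dd x\dd t\leq c_d\,M^{1/d}\big(\norm{\rho u(0)}_{L^1}+\norm{\rho u(T)}_{L^1}\big)\,.
\]
Here the equations hold by (\ref{eq:transport}), and $\norm{\rho u(t)}_{L^1}\leq\sqrt{2ME}$. We conclude by (\ref{eq:holder}) with $\beta=\gamma+1/d$, for which $\beta-1=1/q_0$.

\emph{Proof of (\ref{eq:lower}).} We follow \cite{Ch,Se97}. Let
\[
P(t)=\int p\dd x\,,\qquad H(t)=\frac12\int\rho|x-tu|^2\dd x+\frac{t^2P(t)}{\gamma-1}\,.
\]
We have $H=\frac12\int\rho|x|^2-t\int\rho\,x\cdot u+t^2E$, together with
\[
\frac{\mathrm d}{\mathrm dt}\,\frac12\int\rho|x|^2=\int\rho\,x\cdot u\,,\qquad
\frac{\mathrm d}{\mathrm dt}\int\rho\,x\cdot u=\int\rho|u|^2+d\,P\,.
\]
It follows that
\[
H'(t)=\Big(\frac2{\gamma-1}-d\Big)\,tP(t)\leq\Big(\frac2{\gamma-1}-q_*\Big)\,tP(t)\,,
\]
where the last coefficient is non-negative. From $P\leq(\gamma-1)E$ we deduce $H'\leq2tE$, hence $H(1)\leq E+I$. From $t^2P\leq(\gamma-1)H$ we deduce $tH'\leq(2-q_*(\gamma-1))H$. Integrating this inequality on $[1,T]$, we obtain
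\[
P(T)\leq(\gamma-1)\frac{H(T)}{T^2}\leq(\gamma-1)(E+I)\,T^{-q_*(\gamma-1)}\,.
\]
Together with (\ref{eq:holder}) for $\beta=\gamma$, this gives (\ref{eq:lower}).
\end{proof}

\end{document}
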